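\documentclass{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{{\mathbb{R}}}
\renewcommand{\S}{{\mathbb{S}}}
\renewcommand{\O}{{\mathcal{O}}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lb}{\underline{L}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\tz}{{\tilde z}}

\begin{document}

\title{The sharp lifespan for systems of quasilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems $\Box u=F(u,u',u'')$ in three space dimensions in which $F$ may depend on $u$ but each quadratic term contains a derivative. For compactly supported data of size $\e$, Metcalfe and Rhoads proved existence up to time $\exp(c/\e^{1/3})$. We reach the optimal time $\exp(c/\e)$, which Lindblad had obtained for a single equation. We also bound the constant $c$ from below using H\"ormander's asymptotic system together with a second asymptotic system that describes the inside of the light cone. An example shows that this bound can be attained, and that blow-up can occur while the solution of H\"ormander's system is global. The main tool is a ghost-weighted Morawetz multiplier that passes from the conformal field to the scaling field at the scale $1/\e$.
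\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the lifespan of small solutions of coupled quasilinear wave equations whose nonlinearity involves the undifferentiated unknown. With $\Box=\partial_t^2-\Delta$, $u=(u^1,\dots,u^M)$ and $u'=\partial u=(\partial_tu,\nabla u)$, the problem is
\begin{equation}\label{eq}
\begin{cases}
\Box u^I=F^I(u,u',u'')=h^{I,\alpha\beta}_J(u,u')\partial_\alpha\partial_\beta u^J+G^I(u,u'),\quad (t,x)\in\R_+\times\R^3,\\
u(0,\cdot)=f,\quad \partial_tu(0,\cdot)=g.
\end{cases}
\end{equation}
Repeated indices are summed, Greek ones over $0,\dots,3$ and capital ones over $1,\dots,M$. The functions $h$ and $G$ are smooth, $h(0,0)=0$, and $G$ vanishes to second order at the origin. Our standing hypotheses are
\begin{equation}\label{hyp}
(\partial_{u^J}\partial_{u^K}G^I)(0,0)=0,\qquad h^{I,\alpha\beta}_J=h^{I,\beta\alpha}_J=h^{J,\alpha\beta}_I .
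\end{equation}
The first excludes the products $u^Ju^K$, and the second is the usual symmetry needed for energy estimates. Higher order terms, such as $u^Ju^Ku^L$, are allowed.

\begin{theorem}\label{thm1}
Assume \eqref{hyp} and let $R>0$. There are $c,\e_0>0$, depending only on $F$ and $R$, with the following property. If $f,g\in (C^\infty(\R^3))^M$ are supported in $\{|x|\le R\}$ and
\[\|f\|_{H^9}+\|g\|_{H^8}\le\e<\e_0,\]
then \eqref{eq} has a unique smooth solution for $0\le t\le\exp(c/\e)$.
\end{theorem}

The second result identifies an admissible value of $c$. Fix smooth $f,g$ supported in $\{|x|\le R\}$, and let $T_\e$ be the lifespan of the smooth solution with data $(\e f,\e g)$. Let $u_0$ be the free wave with data $(f,g)$, and let
\[U_0(q,\omega)=\lim_{r\to\infty}ru_0(r+q,r\omega),\qquad (q,\omega)\in\R\times\S^2,\]
be its radiation field, which is smooth and supported in $\{|q|\le R\}$. Denote by $F_2$ the quadratic part of $F$ and by $a^{I,\alpha}_{JK}$ the coefficient of $u^J\partial_\alpha u^K$ in $F_2^I$. With $\hat\omega=(1,-\omega)$, set
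\[Q_\omega(\xi_0,\xi_1,\xi_2)=F_2(\xi_0,\hat\omega\otimes\xi_1,\hat\omega\otimes\hat\omega\otimes\xi_2),\qquad a_\omega^I(\xi_0,\xi_1)=a^{I,\alpha}_{JK}\hat\omega_\alpha\xi_0^J\xi_1^K.\]
H\"ormander's asymptotic system for $U(s,q,\omega)$ is
\begin{equation}\label{H}
2U_{sq}=Q_\omega(U,U_q,U_{qq}),\qquad U|_{s=0}=U_0,\qquad U=0\ \text{ for } q\le -R.
\end{equation}
Let $\tau_H$ be the supremum of those $\tau$ for which \eqref{H} has a smooth solution on $[0,\tau]\times\R\times\S^2$ with $U_q$ compactly supported. For large $q$ such a solution equals a function $U_\infty(s,\omega)$. This provides the boundary value for a second system, for $W(s,\sigma,\omega)$ on $0\le\sigma\le s$:
\begin{equation}\label{W}
2W_{s\sigma}=a_\omega(W,W_\sigma),\qquad W|_{\sigma=0}=U_\infty,\qquad W|_{\sigma=s}=0.
\end{equation}
Let $\tau_*$ be the supremum of those $\tau<\tau_H$ for which \eqref{W} has a smooth solution on $\{0\le\sigma\le s\le\tau\}\times\S^2$. Both systems are solvable for small $\tau$, the first by the energy method for $U_q$ and the second by Picard iteration for $(W,W_\sigma)$.

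\begin{theorem}\label{thm2}
Assume \eqref{hyp}. Then
\begin{equation}\label{liminf}
\liminf_{\e\to0}\e\log T_\e\ge\tau_*.
\end{equation}
Moreover, if $0<\sigma<s<\tau_*$, $t=e^{s/\e}$ and $t-r=e^{\sigma/\e}$, then $\e^{-1}ru(t,r\omega)\to W(s,\sigma,\omega)$ as $\e\to0$.
\end{theorem}

The third result shows that the order in Theorem \ref{thm1} and the constant in Theorem \ref{thm2} cannot be improved in general. In particular, $\tau_*$ cannot be replaced by $\tau_H$.

\begin{theorem}\label{thm3}
For the system
\begin{equation}\label{ex}
\Box u^1=0,\qquad \Box u^2=2\,\partial_tu^1\,\partial_tu^2,\qquad \Box u^3=2\,\partial_tu^1\,\partial_tu^2+4\,u^3\,\partial_tu^3,
\end{equation}
there are radial $f,g\in(C_c^\infty(\R^3))^3$ such that $\tau_H=\infty$ and $\lim_{\e\to0}\e\log T_\e=\tau_*<\infty$.
\end{theorem}

When $F$ is independent of $u$, the lifespan $\exp(c/\e)$ goes back to John and Klainerman \cite{JK}, \cite{K}. Lindblad \cite{L90} allowed dependence on $u$ for $M=1$. His proof uses that $u\,\partial u$ is a derivative, which is false for $u^J\partial u^K$. The same obstruction arises in four space dimensions, where the scalar theorem of \cite{H91} was extended to systems in \cite{MM}. In three dimensions, Metcalfe and Rhoads \cite{MR} obtained the lifespan $\exp(c/\e^{1/3})$ for systems and left the sharp power open; the question is also recorded in \cite[Section 1.1]{Yu}. To our knowledge theirs was the best bound available. Theorem \ref{thm1} settles the question.

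If $a_\omega\equiv0$, then $W=U_\infty(s,\omega)-U_\infty(\sigma,\omega)$ and $\tau_*=\tau_H$. Thus \eqref{liminf} extends the lower bound that John \cite{J87} and H\"ormander \cite{H87} proved for nonlinearities independent of $u$, and we follow their strategy of comparing $u$ with an approximate solution. The system \eqref{W} appears because each dyadic range of $t-r$ makes a contribution of relative size $\e$ through $u^J\partial u^K$, and there are about $1/\e$ such ranges. Kadar \cite{Kad} had already shown, using undifferentiated cubic terms, that global solvability of \eqref{H} need not imply global existence. In Theorem \ref{thm3} the cause is a quadratic term, and the limit of $\e\log T_\e$ is determined.

The central difficulty is to prove $|u|\lesssim\e/t$ with no logarithmic loss. We do so with the multiplier
\[\mu(t+r)(\partial_t+\partial_r)+\mu(t-r)(\partial_t-\partial_r),\qquad \mu(y)=\frac{y^2}{1+\e y}.\]
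The choices $\mu=y$ and $\mu=y^2$ are due to Morawetz \cite{M61}, \cite{M62}. Lindblad and Sterbenz \cite{LSt} used the intermediate powers and observed that the angular terms retain a good sign. We add a ghost weight in the sense of Alinhac \cite{A}, as was done for $r^p$-multipliers in \cite{MR} and, in radial symmetry, for power weights in $t\pm r$ in \cite{KM}. What is new is the $\e$-dependent choice of $\mu$. To recover $u$ from $\partial u$ we need $\int_1^Tdy/\mu(y)\lesssim1$ when $\log T\approx1/\e$, and to absorb the nonlinearity we need $\mu(y)\lesssim y/\e$. Our $\mu$ meets both requirements and is of unit size on the support of the data. In contrast with \cite{MR} we use Lorentz boosts, so we make no claim about exterior domains.

Section 2 contains the weighted energy estimate, and Section 3 the decay and product bounds that accompany it. The three theorems are proved in Sections 4, 5 and 6.

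\subsection{Notation}
We translate time so that the data are given at $t_0=R+1$, and we write
\[r=|x|,\quad \omega=x/r,\quad q=t-r,\quad v=t+r,\quad L=\partial_t+\partial_r,\quad \Lb=\partial_t-\partial_r.\]
A function on $[t_0,T]\times\R^3$ is \emph{admissible} if it is smooth and vanishes for $q\le1$. All estimates below are made in the region $q\ge1$.

We use the standard local theory (see \cite{HKM} and \cite[Chapter 6]{H97}). For small data, \eqref{eq} has a unique smooth local solution, and it is admissible. It can be continued as long as $|(u,u')|$ stays small and $\|(u,\partial_tu)\|_{H^9\times H^8}$ stays bounded.

Throughout, $\tau>0$ is fixed and
\[0<\e\le1,\qquad \e\log T\le\tau.\]
Implicit constants may depend on $\tau$, $R$ and $F$, but never on $\e$ or $T$. The weight $\mu$ is increasing, $\mu(2y)\le4\mu(y)$, and $\mu'(y)=\e^{-1}(1-(1+\e y)^{-2})$ is concave. For $y\ge1$,
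\begin{equation}\label{mu}
\frac y2\le\mu(y)\le\min\Bigl(y^2,\frac y\e\Bigr),\qquad \frac1{\mu(y)}=\frac1{y^2}+\frac\e y,\qquad \int_1^T\frac{dy}{\mu(y)}\le1+\tau.
\end{equation}
When no argument is shown, $\mu$ means $\mu(q)$.

Let $Z$ denote the fields $\partial_\alpha$, $\Omega_{jk}=x_j\partial_k-x_k\partial_j$, $t\partial_j+x_j\partial_t$ and $t\partial_t+r\partial_r$, and put $|Z^{\le k}w|=\sum_{|\nu|\le k}|Z^\nu w|$. Recall from \cite{K} that $[\Box,Z]$ is $0$ or $2\Box$, that $[Z,\partial]$ is a constant linear combination of the $\partial_\alpha$, and that
\begin{equation}\label{qd}
q|\partial w|\lesssim|Zw|,\qquad q|\partial^2w|\lesssim|\partial Z^{\le1}w|.
\end{equation}
Writing $\|\cdot\|$ for the $L^2(\R^3)$ norm at a fixed time, we set
\[E_k[w]=\|\partial Z^{\le k}w\|,\qquad X_k[w]=\|\mu^{\frac12}\partial Z^{\le k}w\|.\]

\section{Weighted energy estimate}
We first recall the energy inequality for $\Box_h=\Box-h^{\alpha\beta}(t,x)\partial_\alpha\partial_\beta$. If the matrices $h^{\alpha\beta}$ are small and have the symmetries in \eqref{hyp}, then pairing $\Box_hw$ with $\partial_tw$ gives, for admissible $w$,
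\begin{equation}\label{energy}
\|\partial w(t)\|^2\lesssim\|\partial w(t_0)\|^2+\int_{t_0}^t\Bigl(\|\Box_hw\|\,\|\partial w\|+\|\partial h\|_{L^\infty}\|\partial w\|^2\Bigr)dt'.
\end{equation}
This will be used at the top order. The weighted estimate is used one order lower, so it is needed only for the flat operator.

\begin{theorem}\label{thmX}
If $w$ is admissible and $t_0\le t\le T$, then
\begin{equation}\label{X}
\|\mu^{\frac12}\partial w(t)\|^2\lesssim\|\partial w(t_0)\|^2+\frac1\e\int_{t_0}^tt'\,\|\mu^{\frac12}\Box w(t')\|^2\,dt'.
\end{equation}
\end{theorem}

\begin{proof}
Let $\phi=rw$, so that $r\Box w=L\Lb\phi-r^{-2}\Delta_\omega\phi$. Define
\[A=\int_{\S^2}|\nabla_\omega w|^2d\omega,\quad e_1=\mu(v)\int_{\S^2}|L\phi|^2d\omega+\mu(q)A,\quad e_2=\mu(q)\int_{\S^2}|\Lb\phi|^2d\omega+\mu(v)A.\]
Multiply the equation by $2(\mu(v)L+\mu(q)\Lb)\phi$ and integrate over $\S^2$. The angular term becomes $r^{-2}(\mu(v)L+\mu(q)\Lb)(r^2A)$. Since $Lq=\Lb v=0$ and $Lv=\Lb q=2$, we obtain
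\begin{equation}\label{id}
2\int_{\S^2}r\Box w\cdot\bigl(\mu(v)L\phi+\mu(q)\Lb\phi\bigr)d\omega=\Lb e_1+Le_2+2\Bigl(\frac{\mu(v)-\mu(q)}r-\mu'(v)-\mu'(q)\Bigr)A.
\end{equation}
The quotient on the right is twice the mean of the concave function $\mu'$ over $[q,v]$. Hence the last term is nonnegative.

Put $\gamma(q)=\int_1^qdy/\mu(y)$, which lies in $[0,1+\tau]$, and
\[\mathcal E(t)=\int_0^{t-1}e^{-\gamma(q)}(e_1+e_2)\,dr.\]
We multiply \eqref{id} by $e^{-\gamma(q)}$ and integrate in $r$. There is no boundary term at $r=0$, because there $v=q$ and $L\phi=-\Lb\phi$, so that $e_1=e_2$. Thus
\begin{equation}\label{id2}
\mathcal E'+2\int\frac{e^{-\gamma}e_1}{\mu(q)}\,dr\le2\iint e^{-\gamma}|r\Box w|\bigl(\mu(v)|L\phi|+\mu(q)|\Lb\phi|\bigr)\,d\omega\,dr.
\end{equation}
As $\mu(v)\le2t/\e$,
\begin{align*}
2|r\Box w|\,\mu(v)|L\phi|&\le\frac{\mu(v)}{\mu(q)}|L\phi|^2+\frac{2t}\e\mu(q)|r\Box w|^2,\\
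2|r\Box w|\,\mu(q)|\Lb\phi|&\le\frac\e t\mu(q)|\Lb\phi|^2+\frac t\e\mu(q)|r\Box w|^2.
\end{align*}
The term with $|L\phi|^2$ is absorbed by the left side of \eqref{id2}, which leaves
\[\mathcal E'\le\frac\e t\mathcal E+\frac{3t}\e\|\mu^{\frac12}\Box w\|^2.\]
The integrating factor $(t/t_0)^\e$ is at most $e^\tau$.

It remains to compare $\mathcal E$ with the norms in \eqref{X}. The identity $|\partial_r\phi|^2=r^2|\partial_rw|^2+\partial_r(r|w|^2)$ and the sign $\mu'\ge0$ give
\begin{equation}\label{phi}
\int|\partial_r\phi|^2dr=\int r^2|\partial_rw|^2dr,\qquad \int\mu(q)|\partial_r\phi|^2dr\ge\int\mu(q)r^2|\partial_rw|^2dr.
\end{equation}
Since $\mu(v)\ge\mu(q)$, it follows that $\mathcal E(t)\gtrsim\|\mu^{1/2}\partial w(t)\|^2$. At time $t_0$ both weights are at most $4t_0^2$, so $\mathcal E(t_0)\lesssim\|\partial w(t_0)\|^2$.
\end{proof}

\section{Sobolev estimates}
The norms $X_k$ control the undifferentiated function at the rate of a free wave.

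\begin{lemma}
If $w$ is admissible, then at each $t\in[t_0,T]$,
\begin{gather}
\|w(t,r\,\cdot)\|_{L^2(\S^2)}\lesssim(rt)^{-\frac12}X_0[w],\qquad \|w\|\lesssim t^{\frac12}X_0[w],\label{trace}\\
|w|\lesssim t^{-1}X_2[w],\qquad|\partial w|\lesssim(tq)^{-1}X_3[w].\label{decay}
\end{gather}
\end{lemma}

\begin{proof}
Integrating $\partial_rw$ inward from $q=1$ and applying the Schwarz inequality, we find
\[\|w(t,r\,\cdot)\|^2_{L^2(\S^2)}\lesssim X_0[w]^2\int_r^{t-1}\frac{d\rho}{\rho^2\mu(t-\rho)}.\]
By \eqref{mu}, the range $\rho\le t/2$ contributes at most $4/(rt)$ to the integral, and the range $\rho\ge t/2$ at most $4(1+\tau)/t^2$. This proves the first bound in \eqref{trace}. The second follows by integrating over $r\le t$.

For $r\ge t/2$, the first bound in \eqref{decay} follows from \eqref{trace} and Sobolev embedding on $\S^2$. For $r\le3t/4$, each $t\partial_j$ is a combination of the fields $Z$ whose coefficients are smooth functions of $x/t$. Sobolev embedding at scale $t$ therefore gives
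\begin{equation}\label{int}
\|w\|_{L^\infty(r\le t/2)}\lesssim t^{-\frac32}\|Z^{\le2}w\|_{L^2(r\le3t/4)},
\end{equation}
and we apply \eqref{trace} once more. The bound on $\partial w$ follows from \eqref{qd}.
\end{proof}

The next lemma treats products in which most vector fields fall on the undifferentiated factor. Its first bound is the Hardy inequality used in \cite{L90}.

\begin{lemma}
If $w$ and $z$ are admissible, then at each $t\in[t_0,T]$,
\begin{gather}
\|q^{-1}w\|\lesssim E_0[w],\label{hardy}\\
\bigl\|\mu^{\frac12}|w||\partial z|\bigr\|\lesssim t^{-1}X_0[w]X_2[z].\label{prod}
\end{gather}
\end{lemma}

\begin{proof}
For $\phi=rw$ we have $\int q^{-2}|\phi|^2dr=-2\int q^{-1}\phi\cdot\partial_r\phi\,dr$. The Schwarz inequality and \eqref{phi} give \eqref{hardy}.

By Sobolev embedding on $\S^2$, the region $r\ge t/2$ contributes at most
\[C\sup_{r\ge t/2}\|w(t,r\,\cdot)\|_{L^2(\S^2)}\,X_2[z]\]
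to the left side of \eqref{prod}. For $r\le3t/4$ we have $\mu(q)\approx\mu(t)$, so \eqref{int} gives $\mu^{1/2}|\partial z|\lesssim t^{-3/2}X_2[z]$ on $r\le t/2$. That region thus contributes at most $Ct^{-3/2}\|w\|X_2[z]$. In both cases \eqref{trace} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
We estimate the difference between $u$ and a comparison function $z$. For Theorem \ref{thm1} it suffices to take $z=0$; the general case is needed in Section 5. We abbreviate $F[z]=F(z,z',z'')$.

\subsection{Stability}
\begin{proposition}\label{stab}
Let $u$ and $z$ be admissible on $[t_0,T]$, with $\Box u=F[u]$. Put
\[w=u-z,\qquad \cR=\Box z-F[z],\qquad N(t)=E_8[w]+X_7[w].\]
Suppose that $N(t)+X_{12}[z]\le K\e$ on $[t_0,T]$. If $\e$ is small enough in terms of $K,\tau,R,F$, then
\begin{equation}\label{stabest}
N(t)^2\le C_0\,t^{C_1\e}\Bigl(N(t_0)^2+\frac1\e\int_{t_0}^tt'\,\|\mu^{\frac12}Z^{\le8}\cR\|^2dt'\Bigr).
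\end{equation}
Here $C_0\ge1$ depends only on $\tau,R,F$, while $C_1\ge1$ may also depend on $K$.
\end{proposition}

\begin{proof}
In this proof $C_K$ and the implicit constants may depend on $K$, but $C$ may not. By \eqref{decay},
\begin{equation}\label{pw}
|Z^{\le5}w|+|Z^{\le10}z|\lesssim\frac\e t,\qquad B:=|\partial Z^{\le4}w|+|\partial Z^{\le9}z|\lesssim\frac\e{tq}.
\end{equation}
In particular $h=h(u,u')$ satisfies $|h|+|\partial h|\lesssim\e/t$. We claim that for $|\nu|\le k\le8$,
\begin{equation}\label{comm}
|\Box_hZ^\nu w|\le C_K\Bigl(\frac\e t|\partial Z^{\le k}w|+\Bigl(B+\frac{\e^2}{t^2}\Bigr)|Z^{\le k}w|\Bigr)+C|Z^{\le k}\cR|.
\end{equation}

By \eqref{hyp} we may write $F[u]=H(u,u')(u',u'')+G_0(u)$, where $H$ is a smooth matrix with $H(0,0)=0$ and $G_0(u)=G(u,0)$ vanishes to third order. Then
\begin{equation}\label{diff}
\Box w=H(u,u')(w',w'')+\bigl(H(u,u')-H(z,z')\bigr)(z',z'')+\bigl(G_0(u)-G_0(z)\bigr)-\cR.
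\end{equation}
Moreover, $\Box Z^\nu w-Z^\nu\Box w$ is a constant linear combination of the $Z^\kappa\Box w$ with $|\kappa|<|\nu|$. When up to eight fields act on a smooth function of $(w,w',z,z')$, at most one factor in each resulting product receives more than four of them. By \eqref{pw}, each factor receiving at most four is $O(\e/t)$.

Consider the first term of \eqref{diff}. Apart from $h^{\alpha\beta}\partial_\alpha\partial_\beta Z^\nu w$, which is included in $\Box_h$, it produces terms bounded by
\[|Z^\kappa H(u,u')|\,|\partial Z^\lambda w|,\qquad|\kappa|,|\lambda|\le k,\quad|\kappa|+|\lambda|\le9.\]
If $|\kappa|\le4$, the first factor is $O(\e/t)$. Otherwise $|\lambda|\le4$, so the second factor is at most $B\lesssim\e/t$, while the first is $\lesssim\e/t+|Z^{\le k}w|+|\partial Z^{\le k}w|$. In either case the product is controlled by the right side of \eqref{comm}.

In the second term, $H(u,u')-H(z,z')$ is a smooth function of $(w,w',z,z')$ times $(w,w')$. Its contribution is therefore $\lesssim B(|Z^{\le k}w|+|\partial Z^{\le k}w|)$. The third term is a sum of smooth multiples of cubic monomials in $(w,z)$, each containing a component of $w$. Retaining the factor of $w$ with the most vector fields, we bound its contribution by $C_K\e^2t^{-2}|Z^{\le k}w|$. This proves \eqref{comm}.

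For $|\nu|\le8$, we deduce from \eqref{comm}, \eqref{pw} and \eqref{hardy} that
\begin{equation}\label{top}
\|\Box_hZ^\nu w\|\le C_K\frac\e tE_8[w]+C\|\mu^{\frac12}Z^{\le8}\cR\|.
\end{equation}
For $|\nu|\le7$, we use \eqref{mu} with \eqref{qd}, \eqref{prod} and \eqref{trace}, respectively, to get
\begin{align*}
\bigl\|\mu^{\frac12}|h||\partial^2Z^\nu w|\bigr\|&\lesssim\e t^{-1}\|q\,\partial^2Z^\nu w\|\lesssim\e t^{-1}E_8[w],\\
\|\mu^{\frac12}B\,Z^{\le7}w\|&\lesssim t^{-1}X_7[w]\bigl(X_6[w]+X_{11}[z]\bigr)\lesssim\e t^{-1}X_7[w],\\
\e^2t^{-2}\|\mu^{\frac12}Z^{\le7}w\|&\lesssim\e^{\frac32}t^{-\frac32}\|Z^{\le7}w\|\lesssim\e t^{-1}X_7[w].
\end{align*}
Together with \eqref{comm} for $k=7$, these give
\begin{equation}\label{low}
\|\mu^{\frac12}\Box Z^\nu w\|\le C_K\frac\e tN(t)+C\|\mu^{\frac12}Z^{\le8}\cR\|.
\end{equation}
Insert \eqref{top} into \eqref{energy}, using $2ab\le(\e/t)a^2+(t/\e)b^2$ for the term containing $\cR$, and insert \eqref{low} into \eqref{X}. The sum of the two estimates is
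\[N(t)^2\le C_0\Bigl(N(t_0)^2+\frac1\e\int_{t_0}^tt'\,\|\mu^{\frac12}Z^{\le8}\cR\|^2dt'\Bigr)+C_1\e\int_{t_0}^tN(t')^2\,\frac{dt'}{t'}.\]
Gronwall's inequality yields \eqref{stabest}.
\end{proof}

\subsection{Continuation}
Take $z=0$ and $\tau=1$, so that $\cR=0$. Expressing the higher time derivatives of $u$ at $t_0$ through the equation, we see that $N(t_0)\le C_2\e$ with $C_2$ depending only on $F$ and $R$. Let $K=4C_0^{1/2}C_2$, and let $C_1$ be the corresponding constant in \eqref{stabest}.

Suppose that the solution exists and satisfies $N\le K\e$ on $[t_0,T]$, where $\e\log T\le1/C_1$. Then \eqref{stabest} gives
\[N\le(eC_0)^{\frac12}C_2\e<K\e/2\]
on that interval. By \eqref{decay} and \eqref{hardy}, this bound also verifies the continuation criterion. The solution therefore exists up to $T=\exp(1/(C_1\e))$. After undoing the time translation, we obtain Theorem \ref{thm1} with $c=1/(2C_1)$. \qed

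\section{Proof of Theorem \ref{thm2}}
Fix $\tau<\tau_*$ and set $T=e^{\tau/\e}$ and $t_1=\e^{-2/3}$. We take $\e$ small, and constants may now depend on $f,g,U,W$. We translate $u_0$ and $U$ along with the time variable, so that they vanish for $q\le1$. Choose $q_1\ge2R+2$ such that $U=U_\infty$ for $q\ge q_1$ and $s\le\tau$. By Huygens' principle, $u_0=0$ for $q\ge q_1$.

From now on the profiles are evaluated at
\[s=\e\log t,\qquad\sigma=\e\log q.\]
Thus $s-\sigma=\e\ell$, where $\ell=\log(t/q)$. Fix a smooth $\beta$ with $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,\infty)$, and put
\[\chi=1-\beta(4r/t),\qquad\eta=1-\beta(q).\]

For a positive weight $p$, we write $w=\O(p)$ if $|Z^\nu w|\le C_\nu p$ for every $\nu$, uniformly in $\e$. Then $\O(p)\O(p')=\O(pp')$, and $\partial\O(p)=\O(p/q)$ by \eqref{qd}. Clearly $t^{\pm1}=\O(t^{\pm1})$. On $r\ge t/4$ we also have $r^{\pm1}=\O(t^{\pm1})$, $q^{\pm1}=\O(q^{\pm1})$ and $\ell=\O(1+\ell)$, and every fixed smooth function of $(s,\sigma,\omega,r/t)$ is $\O(1)$. To check the statements on $q$, note that $Zq$ is one of $\hat\omega_\alpha$, $0$, $-\omega_jq$, $q$.

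We shall use the identity
\begin{equation}\label{P}
\Box\Bigl(\frac{\chi\phi}r\Bigr)=\frac\chi r\Lb L\phi+P\phi,\qquad P\phi=\frac1r[\Lb L,\chi]\phi-\frac\chi{r^3}\Delta_\omega\phi.
\end{equation}
Since $q\approx t$ on the support of $\partial\chi$, the operator $P$ maps $\O(p)$ to $\O(t^{-3}p)$.

\subsection{An interior correction}
Because $W$ vanishes on $\sigma=s$, Taylor's formula gives smooth functions $D(s,\omega)$ and $W_2(s,\sigma,\omega)$ with $W=(s-\sigma)D+(s-\sigma)^2W_2$. Hence, on $r\ge t/4$,
\begin{equation}\label{taylor}
W,\ \nabla_\omega W,\ W_s-D=\O\bigl(\e(1+\ell)\bigr),\qquad W-\e\ell D=\O\bigl(\e^2(1+\ell)^2\bigr).
\end{equation}
The natural approximation $\e\chi W/r$ leaves an error of size $\e^2t^{-3}$ where $q\approx t$, and this is too large for \eqref{stabest}. We cancel it with
\[\Psi=\frac1{2\pi}\int_{\S^2}\frac{D(s,\theta)}{t-x\cdot\theta}\,d\theta-\frac{\chi\ell}rD(s,\omega).\]
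For fixed $s$ the integral is a free wave inside the cone, homogeneous of degree $-1$. Such waves describe the interior asymptotics in \cite{L17} and \cite{LSc}.

\begin{lemma}\label{lemPsi}
We have $\Psi=\O(t^{-1})$, $\partial\Psi=\O(t^{-3/2}q^{-1/2})$, and
\begin{equation}\label{BoxPsi}
\Box\Psi=\frac{\chi D}{rt^2}-P(\ell D)+\O(\e t^{-\frac52}q^{-\frac12}).
\end{equation}
On $r\ge t/2$ we also have $L(r\Psi)=\O(\e t^{-1}+q^{1/2}t^{-3/2})$.
\end{lemma}

\begin{proof}
On $r\le3t/4$, the function $t\Psi$ is smooth in $(s,x/t)$, and the first two bounds are immediate.

On $r\ge t/2$, let $\rho=q/r\in(0,1]$, and let $\bar D(s,y,\omega)$ be the mean of $D(s,\cdot)$ over the circle $\{\theta:\theta\cdot\omega=1-y\}$. On this circle $t-x\cdot\theta=r(\rho+y)$. As $\ell=\log((1+\rho)/\rho)$, we find
\[r\Psi=\Phi(s,\rho,\omega):=D(s,\omega)\log\frac{2+\rho}{1+\rho}+\int_0^2\frac{\bar D(s,y,\omega)-D(s,\omega)}{\rho+y}\,dy.\]
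Points of the circle satisfy $|\theta-\omega|=\sqrt{2y}$, and taking the mean commutes with $\partial_s$ and with rotations. Thus $|\partial_s^i\Omega^\nu(\bar D-D)|\lesssim y^{1/2}$, which gives
\[|\partial_s^i\Omega^\nu\Phi|\lesssim1,\qquad|\partial_\rho^j\partial_s^i\Omega^\nu\Phi|\lesssim\rho^{\frac12-j}\quad(j\ge1).\]
Since $\rho=\O(\rho)$, the chain rule shows that $\Phi,\Phi_s,\nabla_\omega\Phi=\O(1)$ and $\Phi_\rho=\O(\rho^{-1/2})$. The first two bounds follow because $\partial s,\partial\rho,\partial\omega=\O(t^{-1})$. The last one follows from $L(r\Psi)=\e t^{-1}\Phi_s-qr^{-2}\Phi_\rho$.

To prove \eqref{BoxPsi}, let $\Box^0$ and $\partial_t^0$ denote differentiation with $s$ held fixed. Then
\[\Box\Psi=\Box^0\Psi+\frac{2\e}t\partial_t^0\partial_s\Psi+\frac{\e^2\partial_s^2\Psi-\e\partial_s\Psi}{t^2}.\]
The preceding argument, applied to $D_s$ and $D_{ss}$, shows that the last two terms are $\O(\e t^{-5/2}q^{-1/2})$. The integral in $\Psi$ is annihilated by $\Box^0$, and $\Lb L\ell=-t^{-2}$. So \eqref{P} gives
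\[\Box^0\Psi=\frac{\chi D}{rt^2}-P(\ell D)+\frac{2\e}{rt}\,\ell D_s\,\partial_t\chi,\]
and the last term is $\O(\e t^{-3})$.
\end{proof}

\subsection{The approximate solution}
For $t_1\le t\le T$ define
\[\tz=\frac{\e\chi}r\bigl(U+\eta\,(W-U_\infty)\bigr)+\e^2\eta\Psi.\]
This function is smooth and vanishes for $q\le1$.

\begin{lemma}\label{lemz}
We have $\tz=\O(\e/t)$, $\partial\tz=\O(\e/(t\mu))$ and $\Box\tz-F[\tz]=\O(p_1)$, where
\[p_1=(\e t^{-3}+\e^3t^{-2})\mu^{-1}+\e^3t^{-\frac52}q^{-\frac12}.\]
\end{lemma}

\begin{proof}
\emph{The region $q\le q_1$.} Here $\chi=1$ and $\mu\approx1$. Write $W-U_\infty=\sigma W_1$ with $W_1$ smooth. Then
\begin{equation}\label{near}
r\tz=\e U+\e^2\Theta,\qquad\Theta=\eta\,(W_1\log q+r\Psi).
\end{equation}
By Lemma \ref{lemPsi}, $\Theta=\O(1)$ and $L\Theta=\O(\e t^{-1}+t^{-3/2})$. This gives the bounds on $\tz$ and $\partial\tz$. Since $LU=\e U_s/t$ and $\e^2t^{-5/2}\le\e t^{-3}+\e^3t^{-2}$, \eqref{P} yields
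\[\Box\tz=\frac{2\e^2}{rt}U_{sq}+\O(\e t^{-3}+\e^3t^{-2}).\]
For $|\nu|\le2$ we have $\partial^\nu\tz=\e r^{-1}\hat\omega^\nu\partial_q^{|\nu|}U+\O(\e t^{-2}+\e^2t^{-1})$, and therefore
\[F[\tz]=\frac{\e^2}{r^2}Q_\omega(U,U_q,U_{qq})+\O(\e^2t^{-3}+\e^3t^{-2}).\]
As $r^{-1}-t^{-1}=\O(t^{-2})$ in this region, the claim follows from \eqref{H}.

\emph{The region $q\ge q_1$.} Here $\tz=\e\chi W/r+\e^2\Psi=\O(\e/t)$. We have
\[\Lb LW=\frac{2\e^2}{tq}W_{s\sigma}+\frac{\e^2W_{ss}-\e W_s}{t^2}.\]
Combining \eqref{P} and \eqref{BoxPsi}, and then using \eqref{taylor} and $(1+\ell)^2\lesssim(t/q)^{1/2}$, we get
\begin{align*}
\Box\tz&=\frac{2\e^3\chi}{rtq}W_{s\sigma}+\frac{\e^2\chi}{rt^2}(\e W_{ss}-W_s+D)+\e P(W-\e\ell D)+\O(\e^3t^{-\frac52}q^{-\frac12})\\
&=\frac{2\e^3\chi}{rtq}W_{s\sigma}+\O(\e^3t^{-\frac52}q^{-\frac12}).
\end{align*}
By \eqref{taylor} and Lemma \ref{lemPsi},
\[\partial_\alpha\tz=\frac{\e^2\chi}{rq}\hat\omega_\alpha W_\sigma+\O(\e^2t^{-\frac32}q^{-\frac12}).\]
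In particular $\partial\tz=\O(\e^2/(tq))$, which is $\O(\e/(t\mu))$, and $\partial^2\tz=\O(\e^2/(tq^2))$. Consequently every quadratic term of $F[\tz]$ other than $a^{I,\alpha}_{JK}\tz^J\partial_\alpha\tz^K$ is $\O(\e^3t^{-2}q^{-2})$. The higher order terms are $\O(\e^3t^{-3})$. Hence
\[F[\tz]=\frac{\e^3\chi^2}{r^2q}a_\omega(W,W_\sigma)+\O\bigl(\e^3t^{-\frac52}q^{-\frac12}+\e^4t^{-2}q^{-1}+\e^3t^{-2}q^{-2}\bigr),\]
and the error is $\O(p_1)$ by \eqref{mu}. Finally,
\[\frac{\chi^2}{r^2q}-\frac\chi{rtq}=\O(t^{-3}),\]
since the left side equals $1/(r^2t)$ for $r\ge t/2$, and $q\approx t$ elsewhere. The claim now follows from \eqref{W}.
\end{proof}

\subsection{Comparison with the solution}
Let $\beta_1=\beta(t/t_1)$ and
\[z=\beta_1\e u_0+(1-\beta_1)\tz,\qquad t_0\le t\le T.\]
Then $z$ is admissible, $z=\O(\e/t)$ and $\partial z=\O(\e/(t\mu))$; the term in which the derivative falls on $\beta_1$ is covered by \eqref{match} below. By \eqref{mu}, it follows that $X_{12}[z]\le K'\e$ for a constant $K'$.

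By Friedlander's theorem \cite[Theorem 6.2.1]{H97}, for large $r$ the function $ru_0$ is smooth in $(q,\omega,1/r)$ up to $1/r=0$. Hence $ru_0=U_0+\O(t^{-1})$ for $q\le q_1$ and $t\ge t_1$. For $t_1\le t\le2t_1$ we have $U-U_0=\O(\e|\log\e|)$ on $q\le q_1$, and $\ell\lesssim|\log\e|$. Using \eqref{near} for $q\le q_1$ and \eqref{taylor} for $q\ge q_1$, we obtain
\begin{equation}\label{match}
\tz-\e u_0=\O\bigl(\e t^{-2}\mu^{-1}+\e^2|\log\e|\,t^{-1}\bigr),\qquad t_1\le t\le2t_1.
\end{equation}
On $q\ge q_1$ the same argument gives the sharper bound $\O(\e^2(1+\ell)/t)$. As $(1+\ell)/t\le1/q$, this confirms that $(\partial_t\beta_1)(\tz-\e u_0)=\O(\e/(t\mu))$.

The error of $z$ is
\[\cR=(1-\beta_1)(\Box\tz-F[\tz])+[\Box,\beta_1](\e u_0-\tz)+\bigl((1-\beta_1)F[\tz]-F[z]\bigr).\]
The last two terms vanish for $t\ge2t_1$. The commutator maps $\O(p)$ to $\O(p/(tq))$. Both $F[z]$ and $F[\tz]$ are $\O(\e^2t^{-2}q^{-1})$, since each quadratic term contains a derivative. With $p_2=\e^2|\log\e|\,t^{-2}q^{-1}$, we conclude that
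\[|Z^{\le8}\cR|\lesssim p_1\mathbf 1_{\{t\ge t_1\}}+p_2\mathbf 1_{\{t\le2t_1\}}.\]
By \eqref{mu}, with the norms taken over $q\ge1$,
\[\|\mu^{\frac12}p_1\|^2\lesssim\e^2t^{-4}+\e^5t^{-2},\qquad\|\mu^{\frac12}p_2\|^2\lesssim\e^4|\log\e|^2t^{-1}.\]
Therefore
\[\frac1\e\int_{t_0}^Tt\,\|\mu^{\frac12}Z^{\le8}\cR\|^2dt\lesssim\e t_1^{-2}+\e^4\log T+\e^3|\log\e|^2t_1\lesssim\e^{\frac73}|\log\e|^2.\]

Near $t_0$, the difference $w=u-z$ has zero Cauchy data and solves $\Box w=F[u]$, so $N(t_0)\lesssim\e^2$. We apply Proposition \ref{stab} with $K=K'+1$. On any initial subinterval of $[t_0,T]$ on which $u$ exists and $N\le\e$, it gives
\[N\lesssim e^{C_1\tau/2}\e^{\frac76}|\log\e|,\]
and so $N\le\e/2$ for small $\e$. By continuation, $u$ exists on $[t_0,T]$. Since $\tau<\tau_*$ was arbitrary, \eqref{liminf} follows.

In addition, \eqref{decay} gives $|u-z|\lesssim\e^{7/6}|\log\e|/t$. Hence
\begin{align}
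|u|&\lesssim\e/t&&\text{for }t_0\le t\le T,\label{usize}\\
|\e^{-1}ru-W(s,\sigma,\omega)|&\lesssim\e^{\frac16}|\log\e|&&\text{for }2t_1\le t\le T,\ q_1\le q\le t/2.\label{conv}
\end{align}
The time translation changes $s$ and $\sigma$ by $o(1)$, so \eqref{conv} proves the remaining assertion. \qed

\section{Proof of Theorem \ref{thm3}}
\subsection{The asymptotic systems}
Every $U_0\in (C_c^\infty(\R))^3$ is the radiation field of the free wave $(U_0(t-r)-U_0(t+r))/r$, whose data are smooth, radial and compactly supported. We may therefore prescribe $U_0$ in place of $(f,g)$. Let
\[Y(s)=e^{-2s}-e^{-s},\qquad m_\infty=Y'-Y^2=\sum_{j=1}^4c_je^{-js},\qquad(c_1,c_2,c_3,c_4)=(1,-3,2,-1).\]
Take disjoint compact intervals $I_2,I_4,I_1,I_3,I_0$, placed in this order from left to right. Choose $U_0^1$ with $(U_0^1)'=-j$ on $I_j$. Choose $(U_0^2)'$ to be supported in the union of the intervals and of one sign on each, with
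\[\int_{I_j}(U_0^2)'\,dq=-\frac{c_j}j\quad(1\le j\le4),\qquad\int_\R(U_0^2)'\,dq=0.\]
The last condition is arranged on $I_0$. Let $U_0^3=0$.

For \eqref{ex}, the system \eqref{H} gives $U^1=U_0^1$ and $U^2_q=e^{s(U_0^1)'}(U_0^2)'$, and then
\[U^3_s=(U^3)^2+m(s,q),\qquad U^3|_{s=0}=0,\qquad m(s,q)=\int_{-\infty}^qU_q^1\,U_q^2\,dq'.\]
The interval $I_j$ contributes $c_je^{-js}$ to $m$ for $j\ge1$, the interval $I_0$ contributes nothing, and the negative contributions come first. So for each $q$, either $m(\cdot,q)\le0$ or $m(\cdot,q)\le m_\infty$. Comparison with the solutions $0$ and $Y\le0$ of the corresponding Riccati equations shows that
\[\int_0^sm(s',q)\,ds'\le U^3\le0.\]
Thus $U$ is smooth for all $s\ge0$, its $q$-derivative is supported in a fixed interval, and $U^3_\infty=Y$. In particular $\tau_H=\infty$.

In \eqref{W} the first two components solve $W_{s\sigma}=0$ and are global. The equation for the third says that $W_s^3-(W^3)^2$ is independent of $\sigma$. Hence
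\[W^3_s=(W^3)^2+m_\infty(s),\qquad W^3|_{s=\sigma}=0.\]
With $b(s)=\exp(2\int_0^sY)=\exp(-(1-e^{-s})^2)$, the solution is
\[W^3(s,\sigma)=Y(s)-\frac{Y(\sigma)b(s)}{d(s,\sigma)},\qquad d(s,\sigma)=b(\sigma)+Y(\sigma)\int_\sigma^sb(s')\,ds'.\]
The denominator is positive when $\sigma=0$ or $\sigma=s$. For each $\sigma>0$ it tends to $-\infty$ as $s\to\infty$, because $Y(\sigma)<0$ and $b\ge e^{-1}$. So $\tau_*$ is finite and equals the least $s$ for which $d(s,\cdot)$ has a zero in $[0,s]$. Let $\sigma_*\in(0,\tau_*)$ be such a zero. As $d(\cdot,\sigma_*)$ has a simple zero at $\tau_*$,
\begin{equation}\label{diverge}
\int_{\sigma_*}^{\tau_*}\bigl(W^3(s,\sigma_*)\bigr)^2ds=\infty.
\end{equation}

\subsection{Blow-up}
In view of Theorem \ref{thm2}, only the upper bound on $T_\e$ remains. Suppose that for some $\delta>0$ and a sequence $\e\to0$, the solution exists up to $T=e^{(\tau_*+\delta)/\e}$. By uniqueness it is radial and admissible.

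The pair $(u^1,u^2)$ solves a closed system with $a_\omega\equiv0$ and $\tau_H=\infty$, so \eqref{usize} applies to it with $\tau=\tau_*+\delta$. Thus $\tilde u=u^2-\e u_0^2$ satisfies $r|\tilde u|\lesssim\e$ on $[t_0,T]$.

Extend $\psi=r(u^3-\tilde u)$ and $n=r(u^3)^2$ as odd functions of $r$. Then $\psi_{tt}-\psi_{rr}=2n_t$, and $\psi$, $\psi_t$ and $n$ vanish at $t_0$. Consequently
\begin{equation}\label{dal}
\psi(t,r)=\int_{t_0}^tn(t',r+t-t')\,dt'+\int_{t_0}^tn(t',r-t+t')\,dt'.
\end{equation}
We evaluate this on the ray $t-r=q_*:=e^{\sigma_*/\e}$, $r\ge0$. The first integral is nonnegative. In the second, the integrand vanishes for $t'\le q_*/2$ by the support property. For $q_*/2\le t'\le q_*$ it is $O(\e^2/t')$ by \eqref{usize}, which applies to the full system because $\sigma_*<\tau_*$. For $t'>q_*$ the point $(t',t'-q_*)$ lies on the ray, and there $n\ge(ru^3)^2/t'$.

Let $V(s)$ be the value of $\e^{-1}ru^3$ on the ray at time $t=e^{s/\e}$. Since $dt/t=ds/\e$, \eqref{dal} shows that
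\[V(s)\ge\Lambda(s):=-C+\int_{\sigma_*}^sV(s')^2\,ds',\qquad\sigma_*\le s\le\tau_*+\delta,\]
with $C$ independent of $\e$. By \eqref{conv}, $V(s)\to W^3(s,\sigma_*)$ for each $s\in(\sigma_*,\tau_*)$. By \eqref{diverge} and Fatou's lemma, there is then an $s_1<\tau_*$ such that $\Lambda(s_1)\ge1/\delta$ for all small $\e$ in the sequence.

For $s\ge s_1$ we have $\Lambda>0$ and $\Lambda'=V^2\ge\Lambda^2$. Hence $\Lambda$ becomes infinite no later than $s_1+\delta<\tau_*+\delta$, which contradicts the smoothness of $u$. We conclude that $\limsup_{\e\to0}\e\log T_\e\le\tau_*$. \qed

\end{document}
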